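# Vertex-reinforced random walk: almost sure convergence to a stable equilibrium, and localization on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benaïm and Tarrès proved that a vertex-reinforced random walk localizes near any strictly stable equilibrium of the replicator equation with positive probability. They conjectured that whenever the walk localizes, its occupation density converges to a stable equilibrium, and they predicted its asymptotic range. We prove this conjecture for every locally finite graph and every symmetric reinforcement matrix. We also prove that on $\mathbb Z^d$, in every dimension, the walk localizes almost surely, on a star or a unit square together with its outer boundary.

## 1. Introduction

Let $G$ be a connected, locally finite graph, possibly with loops. Let $A=(a_{ij})$ be symmetric and nonnegative, with $a_{ij}>0$ exactly when $i\sim j$. Given initial weights $z_i>0$, put $Z_n(i)=z_i+\#\{1\le k\le n:X_k=i\}$. The vertex-reinforced random walk (VRRW) moves from $X_n$ to $j$ with probability proportional to $a_{X_nj}Z_n(j)$. It *localizes* if it visits finitely many sites. Write $\mathcal R$ for the set of sites visited infinitely often, and $\partial S$ for the outer boundary of a set $S$.

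For a finitely supported probability vector $x$, put
$$H(x)=x\cdot Ax,\qquad F(x)_i=x_i\big((Ax)_i-H(x)\big).$$
An *equilibrium* is a zero $q$ of $F$. Let $S$ be its support, $h=H(q)$, and $T_S=\{v\in\mathbb R^S:\sum v_i=0\}$. By [BT, Lemma 1], $q$ is *stable* if and only if $(Aq)_j\le h$ on $\partial S$ and $(a_{ij}-2h)_{i,j\in S}$ is negative semidefinite. Since $\mathbb R^S=\mathbb Rq\oplus T_S$, the second condition says that $v\cdot Av\le0$ on $T_S$. A stable $q$ is *strictly stable* if $(Aq)_j<h$ on $\partial S$.

### Previous results

The main theorem of Benaïm and Tarrès [BT, Theorem 3], which extends work of Volkov [V], says the following. Given a strictly stable equilibrium, with *positive probability* $\mathcal R=S\cup\partial S$ and $Z_n/n$ converges at a polynomial rate to a nearby strictly stable equilibrium. In particular [BT, Theorem 4], VRRW on $\mathbb Z^d$ with $a_{ij}=1_{i\sim j}$ and any initial weights localizes with positive probability.

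Almost sure results were known for special graphs:

- Pemantle [P] and Benaïm [B] related $Z_n/n$ to the flow of $F$ on complete graphs.
- Limic and Volkov [LV] and Qin and Tarrès [QT] proved convergence, with rates, on complete and complete multipartite graphs with leaves attached.
- On $\mathbb Z$, Pemantle and Volkov [PV] proved localization, and Tarrès [T1] proved that $|\mathcal R|=5$.
- Volkov [V] proved localization on trees of bounded degree, and conjectured it for all graphs of bounded degree.

To my knowledge, convergence on a general finite graph was open, and so was almost sure localization on $\mathbb Z^d$ for every $d\ge2$.

### New results

**Theorem A.** *For any $G$, $A$ and $z$, almost surely on the event of localization, $Z_n/n$ converges to a stable equilibrium $q$. Moreover $\log Z_n(j)/\log n\to(Aq)_j/h$ for every $j$, and*
$$S\cup\partial S\subseteq\mathcal R\subseteq S\cup\partial S\cup\partial(\partial S).$$
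*If $q$ is strictly stable, then $\mathcal R=S\cup\partial S$, the convergence has a polynomial rate, and $Z_n(j)/n^{(Aq)_j/h}$ has a limit in $(0,\infty)$ for every $j$. If the edge weights are random and every finite family of them has a density, then almost surely every stable equilibrium is strictly stable.*

This contains the conjecture stated after Proposition 1 of [BT].

**Theorem B.** *If $G$ is bipartite and $a_{ij}=1_{i\sim j}$, the limit in Theorem A is almost surely strictly stable.*

**Theorem C.** *Let $G=\mathbb Z^d$, $a_{ij}=1_{i\sim j}$, $X_0=0$, $z_0\ge1$, and $z_i=1$ for $i\ne0$. Almost surely the walk localizes, $Z_n/n$ converges, and $\mathcal R=S\cup\partial S$, where $S$ is either a site with its $2d$ neighbours or, if $d\geq2$, a unit square. Accordingly $|\mathcal R|$ equals $2d^2+2d+1$ or $8d-4$.*

Thus on $\mathbb Z^2$ the walk almost surely ends on 13 or 12 sites. The case $d=1$ is the theorem of [T1]. Volkov's conjecture for arbitrary graphs of bounded degree is not settled here.

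### Method and credits

The obstacle identified in [BT] is that the walk may mix too slowly to follow the flow of $F$. We replace mixing estimates by electrical estimates that hold for all weights (Section 2), and prove that bottlenecks cannot persist (Sections 4 and 5). Convergence and stability follow in Sections 6 and 7. On $\mathbb Z^d$ this scheme needs an a priori bound on the speed of the walk, which is proved in Section 3.

The continuous-time representation is from [T2, QT], and Poisson equations are used for VRRW in [B, BT, QT]. The idea that each new layer offers a chance of trapping, controlled by a Pólya urn, is from [PV]. Proposition 5 adapts the fictitious-play argument of Monderer and Shapley [MS]. The entropy argument in Section 6 follows [AH, LA]. For general theorems on avoiding unstable equilibria see [RT]; we give a direct argument with two copies of the walk.

## 2. Preliminaries

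On the event that the walk stays in the ball of radius $r$, it has the same law as the walk on the ball of radius $r+2$. It therefore suffices to prove the statements about the walk in Theorems A and B on finite graphs. **From now on, $G$ is either finite or as in Theorem C.**

Let $\Delta$ be the maximal degree and $\bar a=\max a_{ij}$. For a vector $y$ and a set $B$, write $y_B=\sum_{i\in B}y_i$. The positive constants $c,C$ may change from line to line.

### Continuous time

Let the walk jump from $i$ to $j$ at rate $a_{ij}Z_j(t)$, where $Z_j(t)$ is $z_j$ plus the number of jumps to $j$ so far. Jumps along loops count. The jump chain is the VRRW. On $\mathbb Z^d$ new sites are discovered at rate at most $2d$, so there is no explosion. Let $L_i(t)$ be the time spent at $i$, and put
$$\ell=AL,\qquad m(t)=\max_j\ell_j(t).$$
We call $\ell_j$ the *level* of $j$.

There is an equivalent description. Take independent $W_j\sim\mathrm{Gamma}(z_j,1)$ and, given $W$, jump from $i$ to $j$ at rate $a_{ij}w_j(t)$, where
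$$w_j=W_je^{\ell_j}.$$
Indeed, the likelihood of a path in this model is proportional to $\prod_jW_j^{Z_j-z_j}e^{-(w_j-W_j)}$. Given the path, $w_j$ is therefore $\mathrm{Gamma}(Z_j,1)$, with mean $Z_j$. Given $W$, the counting process $Z_j-z_j$ has compensator $w_j-W_j$. Except in Section 3, we work conditionally on $W$.

A counting process $N$ with continuous compensator $\Lambda$ is a time-changed Poisson process, so
$$\mathbb P\big(\exists t:\ |N_t-\Lambda_t|>\Lambda_t/2+u\big)\le2e^{-cu}.\tag{2.1}$$
Let $V_T=G$ if $G$ is finite, and $V_T=\mathbb Z^d\cap[-T^2,T^2]^d$ otherwise. By Borel–Cantelli, almost surely for all large $T$, the walk visits no site adjacent to $G\setminus V_T$ before time $2T$, and
$$|\log W_j|\le C\log T,\qquad |Z_j(t)-w_j(t)|\le w_j(t)/2+T\qquad(j\in V_T,\ t\le2T).\tag{2.2}$$
For times up to $2T$ we may therefore estimate probabilities for the walk on the finite graph $V=V_T$.

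### Electrical estimates

Give $V$ the conductances $c_{ij}=a_{ij}w_iw_j$. Put
$$\mathcal Lf(i)=\frac1{w_i}\sum_jc_{ij}\big(f(j)-f(i)\big),\qquad \mathcal E(g)=\sum_{\{i,j\}}c_{ij}\big(g(i)-g(j)\big)^2.$$
For $b$ of sum zero, let $\mathcal E^*(b)=\sup_g(b\cdot g)^2/\mathcal E(g)$. If $f_t$ is adapted and Lipschitz in time, then
$$f_t(X_t)-f_0(X_0)-\int_0^t(\mathcal Lf_s+\dot f_s)(X_s)\,ds\tag{2.3}$$
is a martingale.

Let $G_O$ be the inverse of the weighted Laplacian with zero boundary values on $O\neq\emptyset$. Then $0\le G_O(i,j)\le G_O(i,i)=R(i,O)$. This effective resistance is nonincreasing in time.

By the matrix-tree theorem, $G_O(i,j)$ is a ratio of two polynomials with nonnegative coefficients, both affine in each conductance. At any instant at most $\Delta^2$ conductances change, at logarithmic rates at most $2\bar a$. Hence
$$|\dot G_O(i,j)|\le C\,G_O(i,j).\tag{2.4}$$
The constant does not depend on $|V|$ or on the weights. The next two lemmas hold from any initial state, and hence after any stopping time.

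**Lemma 1.** *Let $O\subseteq U\subseteq V$ and $X_0\in U$. Suppose that at time $0$ we have $1/w_o\le\beta$ for $o\in O$ and $R(i,O)\le\beta$ for $i\in U$. Let $\tau\le t_0$ be a stopping time up to which $w_{V\setminus U}\le\mu$. Then, for $0<\rho\le1$,*
$$\mathbb P\big(L_{V\setminus U}(\tau)\ge\rho\big)\le C\beta\mu(1+t_0)/\rho.$$

*Proof.* Let $g=\sum_{j\notin U}w_jG_O(\cdot,j)$. By (2.4), $|\dot g|\le C_1g$. On $U$ we have $g\le\beta\mu$. Also $\mathcal Lg=-1$ off $U$ and $\mathcal Lg=0$ on $U\setminus O$. On $O$ we have $\mathcal Lg\le\beta\mu$, because the total current into $O$ is $w_{V\setminus U}$.

Let $\tau'$ be the minimum of $\tau$ and the first time that $g(X)\ge1/(2C_1)$. By (2.3),
$$\mathbb E\,g_{\tau'}(X_{\tau'})+\tfrac12\mathbb E\,L_{V\setminus U}(\tau')\le C\beta\mu(1+t_0).$$
Apply Markov's inequality to both terms. ∎

We use the John–Nirenberg inequality in the following form. If a martingale on $[0,1]$ has jumps at most $\sqrt\alpha$, and $\mathbb E[(M_1-M_\sigma)^2\mid\mathcal F_\sigma]\le\alpha$ for all stopping times $\sigma$, then $\mathbb E\sup|M-M_0|^4\le C\alpha^2$.

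For $B\subseteq V$ and $j\in B$, put $x^B=w1_B/w_B$ and $e^B_j(t)=L_j(t)-\int_0^tx^B_j\,dL_B$.

**Lemma 2.** *Suppose that $w_jw_lR(j,l)/w_B\le\varepsilon\le1$ at time $0$ for all $j,l\in B$. There is a martingale $M$ which, on $[0,1]$, has jumps $O(\varepsilon)$ and satisfies*
$$e^B=M+O(\varepsilon),\qquad \mathbb E\sup|M|^4\le C\varepsilon^2.$$
*Let $\psi$ be an adapted, bounded, Lipschitz process in $\mathbb R^B$, and let $b_i=w_i(\psi_i-\psi\cdot x^B)1_B(i)$. For stopping times $\tau\le1$,*
$$\mathbb E\Big(\int_0^\tau\psi\cdot dM\Big)^2=2\,\mathbb E\int_0^\tau\frac{\mathcal E^*(b)}{w_B}\,dL_B+O(\varepsilon^{3/2}).\tag{2.5}$$
*The constants may depend on $|B|$ and on the bounds for $\psi$.*

*Proof.* Let $f^j=\sum_{l\in B}(w_jw_l/w_B)\,G_{\{l\}}(\cdot,j)$. Then $\mathcal Lf^j=-(1_j-x_j^B1_B)$, and $f^j,\dot f^j=O(\varepsilon)$ on $[0,1]$. Let $M_j$ be the martingale (2.3) of $f^j$, defined for all times. Then $e^B=M+O(\varepsilon)$ on $[0,1]$.

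The martingale of $f=\sum_j\psi_jf^j$ is $\int\psi\cdot dM$, and its bracket has density $\mathcal Lf^2-2f\mathcal Lf$. Applying (2.3) to $f^2$ gives
$$\mathbb E\Big(\int_0^\tau\psi\cdot dM\Big)^2=2\,\mathbb E\sum_{i\in B}\int_0^\tau f(i)(\psi_i-\psi\cdot x^B)\,dL_i+O(\varepsilon^2).$$
The right side is $O(\varepsilon)$, also when we start from a stopping time. This gives the fourth moment bound.

Now substitute $dL_i=x_i^B\,dL_B+de_i^B$. Integration by parts bounds the contribution of $de^B$ by $C\varepsilon\,\mathbb E\sup|e^B|=O(\varepsilon^{3/2})$. Finally $-w_i\mathcal Lf(i)=b_i$, so $f\cdot b=\mathcal E^*(b)$. ∎

## 3. The walk on $\mathbb Z^d$ is slow

**Proposition 3.** *Almost surely, $m(t)\ge t^{9/10}$ for arbitrarily large $t$.*

*Proof.* This is clear when the range is finite, so let $G=\mathbb Z^d$. In this section we use the rates $Z_j$ and do not condition on $W$. Put $N_v=\sum_{u\sim v}Z_u$. Every visit to $v\ne0$ follows a visit to a neighbour, so $Z_v\le N_v$.

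Let $\tau_D$ be the first time that $\|X\|_\infty=D+2$. If $D$ is large and $D^{11d}<\tau_D<\infty$, then $m(\tau_D)\ge\tau_D/(2D+5)^d\ge\tau_D^{9/10}$. By Fatou's lemma, it suffices to show that $\mathbb P(\tau_D\le D^{11d})\to0$ along a subsequence. By symmetry we may restrict to $X_{\tau_D}\in\Pi_{D+2}$, where $\Pi_k=\{v:v_1=k\}$. Write $v^\pm=v\pm(1,0,\dots,0)$, and call the other neighbours of $v$ *lateral*. Put
$$\tau=\tau_D\wedge D^{11d},\qquad\Gamma=D^{1/5},\qquad\gamma=(\log D)^2,\qquad\theta=(\log D)^3.$$

**Step 0: preparation.** Consider VRRW started at $0$, with weight $2$ on the nonpositive first axis and $1$ elsewhere. By the result of [BT] quoted above, for some $r$ it stays in $[-r,r]^d$ with positive probability. For our walk, the numbers
$$p_D=\mathbb P\big(D\le\sup_t\|X_t\|_\infty\le D+2r+4\big)$$
are summable. We let $D\to\infty$ along a subsequence on which $p_D\le1/D$.

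Let $\mathcal C$ be the event that at time $\tau_D$ the walk jumps from some $v\in\Pi_{D+1}$ with $Z_v\le\Gamma$ to $v^+$. Given $\mathcal C$, it makes $r+2$ further steps in the same direction with probability at least $c/\Gamma$. It then sees the above configuration within distance $r+1$. Hence
$$\mathbb P(\mathcal C)\le C\Gamma p_D\le C\Gamma/D.\tag{3.1}$$

Let $Z_{uv}$ count the jumps from $u$ to $v$. Let $\Omega$ be the event that the following hold up to time $\tau$, for all sites in $[-D-5,D+5]^d$:

- (a) $e^{\ell_v-\gamma}\le Z_v\le C\gamma e^{\ell_v}$.
- (b) $\frac12\int Z_v\,dL_u-\gamma\le Z_{uv}\le2\int Z_v\,dL_u+\gamma$ whenever $u\sim v$.
- (c) The total time spent at sites $v\in\Pi_{D+1}$ while $Z_v\le\Gamma$ is at most $D^{-1/2}$.

Then $\mathbb P(\Omega)\to1$. For (a) and (b), use (2.1) and the fact that, with high probability, $D^{-d-1}\le W_v\le\gamma$ throughout the box. For (c), note that before $\tau_D$ the walk jumps from $\Pi_{D+1}$ to $\Pi_{D+2}$ at rate $1$. The expected time in (c) is therefore at most $\mathbb P(\mathcal C)$.

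On $\Omega$, summing (b) gives $\int N_v\,dL_v\le C\gamma Z_v$. We record three consequences.

- (d) If $L_v(t)\ge L_v(t')+1$, then $\ell_v(t)\ge\ell_u(t')-O(\gamma)$ for every $u\sim v$. In particular $\ell_v\ge L_v-O(\gamma)$ at all times.
- (e) The time spent at $v$ before $t$ while $N_v\ge gZ_v$ is at most $(C\gamma/g)\log(C\gamma Z_v(t))$. Indeed, with $I=\int N_v\,dL_v$, at such times $dL_v\le C\gamma\,dI/(g(1+I))$.
- (f) If $u\sim v$ and $\ell_v-L_u\le1/4$, then $Z_v\le2Z_{uv}+C\gamma$. This follows from (b) applied to the other neighbours of $v$.

A site $y\in\Pi_D$ becomes, and then remains, *active* at the first time $\alpha_y$ at which the following hold: $X=y$, $N_y\le D^{12d}Z_y$, and either $N_y\ge e^\theta$ or a lateral neighbour of $y$ is already active. Call $y$ *primary* if no lateral neighbour became active before it.

Let $\sigma$ be the first time that the walk is at some $y\in\Pi_D$ with $N_y\le\Gamma Z_y$, while neither $y$ nor any lateral neighbour is active. Let $\omega$ be the first time that $L_{\Pi_{D+1}}=1/8$, and put $\rho=\tau\wedge\sigma\wedge\omega$.

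Whenever the walk is at $y$ before $\alpha_y\wedge\rho$, either $N_y>D^{12d}Z_y$ or $\Gamma Z_y<N_y<e^\theta$. So by (a) and (e), uniformly in $y$,
$$L_y(\alpha_y\wedge\rho)=o(1)\quad\text{on }\Omega.\tag{3.2}$$

**Step 1: the structure of the active sites.** A *second neighbour* of $x$ is another site that shares a neighbour with $x$. Call $x$ a *leader* once $L_x$ reaches $\theta/2$, provided that no second neighbour has done so earlier. Two leaders are never second neighbours.

*Claim. On $\Omega$, if $\alpha_y\le\rho$, then at time $\alpha_y$ the site $x=y^-$ is a leader and $\ell_y\ge0.9\,\theta$.*

We use the following consequence of (d).

> $(*)$ Suppose that $L_x(t)\ge0.6\,\theta$ and $\ell_x(t)\le L_x(t)+O(\gamma)$. At a time $t^-$ with $L_x(t^-)=L_x(t)-1$, every second neighbour of $x$ has local time $O(\gamma)$. In particular $x$ is a leader.

By (a), at time $t=\alpha_y$ we have $\ell_y\ge\ell_u-O(\gamma)$ for all $u\sim y$. If $y$ is primary, then $\ell_y(t)\ge\theta-O(\gamma)$, and $\ell_y(t)=L_x(t)+O(1)$ by (3.2). So $(*)$ applies to $x$ at time $t$.

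For the other sites we use induction on the order of activation. Such a site $y$ has exactly one active lateral neighbour $y'$, since two would give two leaders adjacent to $x$. Put $x'=(y')^-$ and $P=L_x+L_{y'}$. Then
$$P(t)+O(1)=\ell_y(t)\ge\max\big(\ell_x(t),\ell_{y'}(t)\big)-O(\gamma)\ge0.9\,\theta-O(\gamma).$$
If $L_{y'}(t)\le3$, then $(*)$ applies to $x$ at time $t$.

Otherwise choose $t'$ with $P(t')=P(t)-2$. By (3.2), $t'>\alpha_{y'}$. Both $x$ and $y'$ are adjacent to $x'$, and (d) applies to one of them, so $\ell_{x'}(t')\le P(t')+O(\gamma)$. Thus all neighbours of $x'$ other than $x,y'$ have local time $O(\gamma)$ at time $t'$. By the induction hypothesis, $y'$ must be primary. Let $t''<\alpha_{y'}$ be the time $t^-$ that $(*)$ provides for $x'$. At time $t''$,
$$L_{x'}\ge\theta-O(\gamma),\qquad\ell_x=L_{x'}+O(\gamma),\qquad L_{x'}\le\ell_{x'}+O(\gamma)=L_x+O(\gamma).$$
So $(*)$ applies to $x$ at time $t''$.

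In both cases $x$ is a leader. It follows that $y'$ is primary, since otherwise two leaders would be adjacent to $x'$. Hence $\ell_y(t)\ge\ell_{y'}(\alpha_{y'})-O(\gamma)\ge\theta-O(\gamma)$. The constants do not accumulate, because the estimates for primary sites did not use the induction. This proves the claim.

**Step 2: $\mathbb P(\Omega,\ \sigma<\tau\wedge\omega)\to0$.** For $y\in\Pi_D$, write $x=y^-$ and let $T_y$ be the time of the first visit to $y$. Let $\mathcal A_y$ be the event that $T_y<\tau_D$ and that, at time $T_y$,
$$N_{y^+}\le\Gamma,\qquad N_x\ge\min(N_y/\Gamma,\ e^{\theta/3}).$$
On $\mathcal A_y$, the next two steps realize $\mathcal C$ through $y^+$ with probability at least $1/(\Gamma N_y)$. These outcomes are disjoint for different $y$, so
$$\sum_y\mathbb E\big[1_{\mathcal A_y}/N_y(T_y)\big]\le\Gamma\,\mathbb P(\mathcal C).\tag{3.3}$$

Suppose that $\Omega$ holds, $\sigma<\tau\wedge\omega$, and $X_\sigma=y$. We first check $\mathcal A_y$. By (3.2) and (a), $y^+$ and its lateral neighbours have weights at most $C\gamma$. Since $Z_y(T_y)=2$, this gives the first condition. For the second, let $y'$ be a lateral neighbour of $y$ and $x'=(y')^-$. If $y'$ has an active lateral neighbour at time $T_y$, then $x'$ is adjacent to a leader, so $N_x\ge Z_{x'}\ge e^{\theta/3}$. If no such $y'$ exists, (f) gives $Z_{y'}\le2Z_{x'}+C\gamma$ for every $y'$, and so $N_y\le C\gamma N_x$.

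Next put $p=\sup_{[T_y,\sigma]}Z_y/N_x$. By (b), $\int_0^{T_y}Z_y\,dL_x\le C\gamma$. Hence (f) and (b) give, at time $\sigma$,
$$N_y/\Gamma\le Z_y\le C\gamma(1+pZ_x)\le C\gamma(1+pN_y).$$
So either $N_y(T_y)\le C\gamma\Gamma$ or $p\ge1/(C\gamma\Gamma)$.

The process $e^{-(\ell_y-L_x)}Z_y/N_x$ is a supermartingale. While the walk is at $x$, the ratio is a Pólya urn proportion and has no drift. At another neighbour of $y$, the ratio has drift at most $Z_y/N_x$, which the exponential cancels. Elsewhere it can only decrease.

This supermartingale is at most $2/N_x$ at time $T_y$, and in the situation above $\ell_y-L_x\le1/4$ up to time $\sigma$. The maximal inequality, (3.3) and (3.1) give
$$\mathbb P(\Omega,\ \sigma<\tau\wedge\omega)\le C\gamma\Gamma\sum_y\mathbb E\Big[1_{\mathcal A_y}\Big(\frac1{N_y(T_y)}+\frac1{N_x(T_y)}\Big)\Big]\le\frac{C\gamma\Gamma^4}D+o(1)\to0.$$

**Step 3: the last layer.** Suppose that $\Omega$ holds and $\rho=\tau\wedge\omega$. Let $v=y^+\in\Pi_{D+1}$ and $t\le\rho$ satisfy $Z_v(t)>\Gamma$. Since $\ell_v\le L_y+1$, (a) gives $L_y(t)\ge3$. So $y$ is active.

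At time $\alpha_y$ some neighbour of $y$ has level at least $0.9\,\theta-O(\gamma)$, by the claim and $N_y\ge Z_y$. That level then increases at least as fast as $L_y$. By (d), $\ell_y(t)\ge0.9\,\theta+L_y(t)-O(\gamma)$, and so $N_v\ge Z_y\ge e^{\theta/2}Z_v$ at time $t$.

Now (e) and (c) give $L_{\Pi_{D+1}}(\rho)\le2D^{-1/2}$. In particular $\rho=\tau$. The probability of entering $\Pi_{D+2}$ within the first $2D^{-1/2}$ units of time spent in $\Pi_{D+1}$ is at most $2D^{-1/2}$. Together with Step 2, this proves the proposition. ∎

## 4. The maximal level grows linearly

**Lemma 4.** *Almost surely, for every large integer $l$ with $m(l)\ge l^{2/3}$,*
$$\mathrm{Leb}\{t\in[l,l+1]:\ \ell_{X_t}(t)\le m(t)-l^{2/5}\}\le l^{-2}.$$

*Proof.* Put $\gamma_k=(\log k)^2$. Almost surely, all large integers $k$ have the following property.

> $(P_k)$ If no $j\in V_k$ has $|\ell_j(k)-\theta|\le\gamma_k$, then after its first visit to $U=\{j:\ell_j(k)>\theta\}$ during $[k,k+2]$, the walk spends less than $(k+1)^{-2}$ of the rest of this interval outside $U$.

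Indeed, there are at most $|V_k|$ such nonempty sets $U$. For each, Lemma 1 with $O=U$ and (2.2) bound the failure probability by $k^Ce^{-2\gamma_k}$.

Let $j$ be a site of level $m(l)$ at time $l$, and let $s\le l$ be the time of the last jump to $j$. Since $Z_j(s)=Z_j(l)$, (2.2) gives $\ell_j(s)\ge m(l)-2$. In particular $s\ge cl^{2/3}$. Put
$$\theta_p=m(l)-2-3p\gamma_l,\qquad 1\le p\le\bar p=\lceil l^{1/3}\log l\rceil.$$

Suppose that the conclusion fails. Let $k_p$ be the first integer $k\ge\lfloor s\rfloor$ such that the walk spends more than $k^{-2}$ of $[k,k+1]\cap[s,\infty)$ at levels at most $\theta_p$. Then $k_1\le\dots\le k_{\bar p}\le l$.

If $s\ge k_p-1$, the walk is above level $\theta_p$ at time $s$. Otherwise it is above that level at some time in $[k_p-1,k_p]$, by the minimality of $k_p$. In either case $(P_{k_p-1})$ forces the existence of a site $j_p$ with $|\ell_{j_p}(k_p-1)-\theta_p|\le\gamma_l$.

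Levels never decrease, so the sites $j_p$ are distinct. All of them have level at least $m(l)/2$ at time $l$. This contradicts $\sum_j\ell_j(l)\le\Delta\bar al$. ∎

**Proposition 5.** *Almost surely there is $h>0$ such that $m(t)/t\to h$ and $\sum_iL_i(t)\big(m(t)-\ell_i(t)\big)=o(t^2)$.*

*Proof.* Put $Q=L\cdot AL/t^2$. Then $Q\le m/t\le\bar a$ and
$$Q'=\frac2t\Big(\frac mt-Q\Big)-\frac2{t^2}\big(m-\ell_{X_t}\big).$$
If $m(l)\ge l^{2/3}$, the last term has integral $O(l^{-8/5})$ over $[l,l+1]$, by Lemma 4.

By Proposition 3, choose a large $t_0$ with $m(t_0)\ge t_0^{9/10}$. Since $(L\cdot AL)'=2\ell_{X_t}$, Lemma 4 gives $Q(2t_0)\ge t_0^{-1/10}/4$. By induction over unit intervals, $Q\ge t_0^{-1/10}/8$ at all later times. Indeed, this bound implies $m(l)\ge l^{2/3}$, and the accumulated loss is $O(t_0^{-3/5})$.

Hence $Q$ converges to some $h>0$, and $\int^\infty(m/t-Q)\,dt/t<\infty$. The nonnegative function $m/t-Q$ has derivative $O(1/t)$, so it tends to $0$. Both assertions follow. ∎

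## 5. Bottlenecks disappear

Put $n(t)=\sum_j(w_j(t)-W_j)$ and $x(t)=(w(t)-W)/n(t)$.

**Proposition 6.** *Almost surely there is $\kappa>0$ such that, for all large $s$ and all $t\ge s$,*
$$\Big\|L(t)-L(s)-\int_s^tx(u)\,du\Big\|_1\le e^{-\kappa s}.$$

*Proof.* Fix a rational $h_0>0$. It suffices to work on the event $\{h_0<h<1.005\,h_0\}$. Constants may depend on $h_0$.

**Windows and blocks.** Fewer than $N_0=\lceil4\Delta\bar a/h_0\rceil$ sites have level at least $h_0T/2$ at time $T$. Put $\xi=h_0/(100N_0)$, $\eta=\xi/(8\bar a)$, and $T_p=(1+p\eta)T$. Let $T$ run through the powers of $(1+2\eta)/(1+\eta)$, so that the intervals $[T_1,T_2]$ cover all large times.

We consider only those $T$ for which $h_0T\le m(T)\le1.01\,h_0T$ and the bound on $W$ in (2.2) holds. This condition is $\mathcal F_T$-measurable and holds eventually.

Some subinterval of $[0.97\,h_0T,\,0.98\,h_0T]$ of length $\xi T$ contains no level $\ell_j(T)$. Let $U$ be the set of sites whose levels lie above it. Call the connected components of $U$ *blocks*. Throughout the window $[T,T_4]$, for $i\in U$,
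$$w_{V\setminus U}\le e^{-\xi T/3}w_i,\qquad e^{0.96h_0T}\le w_i\le w_U\le e^{1.02h_0T}.\tag{5.1}$$
In particular, resistances between sites of one block are at most $Ce^{-1.92h_0T}$.

Call the window *regular* if the walk stays away from the boundary of $V_T$, (2.2) holds, and:

- (R1) For each block $B$, $\log w_B$ increases by at least $h_0\eta T/2$ on each $[T_p,T_{p+1}]$, $0\le p\le3$.
- (R2) The time spent outside $U$ during $[T+2,T_4]$ is at most $e^{-\xi T/4}$.
- (R3) For each block $B$, $e^B$ oscillates by at most $e^{-h_0T/6}$ on the window.

Almost surely on our event, all late windows are regular. For (R1), any site of $B$ has a neighbour $i$ with $L_i(T)\ge cT$. By Proposition 5, $\ell_i(t)=ht+o(T)$ on the window. Hence $i\in B$ and $\log w_B(t)=ht+o(T)$. For (R2), the walk visits $U$ during $[T,T+2]$ by Lemma 4, and we apply Lemma 1 with $O=U$ and Borel–Cantelli. For (R3), apply Lemma 2 on unit intervals, with $\varepsilon=Ce^{-0.9h_0T}$.

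In a regular window, $H(x^B)\ge c$ for each block $B$. Indeed, every visit to the heaviest site $i$ of $B$ follows a visit to a neighbour. By (2.2), some neighbour $j$ has $w_j\ge cw_i$, and $j\in B$ by (5.1).

For $T+2\le s\le t\le T_4$ and $j\in B$, (R2) and (R3) give
$$\log\frac{w_j(t)}{w_j(s)}=\int_s^t(Ax^B)_j\,dL_B+O(e^{-cT}).\tag{5.2}$$
Integrating $x^B\cdot d\log w$ by parts gives $\log(w_B(t)/w_B(s))=\int_s^tH(x^B)\,dL_B+o(1)$. Hence
$$c\big(L_B(t)-L_B(s)\big)-1\le\log\frac{w_B(t)}{w_B(s)}\le\bar a\big(L_B(t)-L_B(s)\big)+1.\tag{5.3}$$

We will twice use the following consequence of Lévy's zero–one law. Suppose that a certain situation arises at a stopping time in the window, and that the window is then irregular with conditional probability at least $c$. Then, almost surely on our event, the situation arises in only finitely many windows.

**Step 1: the blocks have comparable weights.** Let $\Lambda$ be a large constant. Suppose that at a stopping time $\sigma\in[T+2,T_3]$ the walk is in a block of weight at least $e^\Lambda\mu$, where $\mu=w_{B'}(\sigma)$ for another block $B'$. We show that the window is irregular with conditional probability at least $1/2$.

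Let $\sigma_p$ be the minimum of $T_4$ and the first time from $\sigma$ on at which the walk is in a block of weight at least $e^{p\Lambda}\mu$. Thus $\sigma_1=\sigma$.

Suppose that $\sigma_p<T_4$ and $w_{B'}(\sigma_p)\le e^{\bar a}\mu$. At time $\sigma_p$ we can split the blocks into heavy and light ones, so that the walk is in a heavy block, $B'$ is light, and each heavy block outweighs each light block by a factor at least $e^{(p\Lambda-\bar a)/N_0}$. Let $U^+$ be the union of the heavy blocks. Say that stage $p$ *fails* if the walk spends time $2^{-p}$ outside $U^+$ between $\sigma_p$ and $\sigma_{p+1}\wedge(\sigma_p+C_2p\Lambda)$. Here $C_2$ is a large constant independent of $\Lambda$.

No light block is adjacent to $U^+$. So until the stage ends or fails, the light blocks grow by a factor at most $e^{\bar a2^{-p}}$. Apply Lemma 1 to $U^+$, with $O$ consisting of the heaviest site of each heavy block. By (5.1), we may take $\beta$ to be a constant divided by the least weight of a heavy block. Stage $p$ therefore fails with probability at most $C2^pp\Lambda e^{-p\Lambda/N_0}$. For large $\Lambda$ these bounds sum to at most $1/2$.

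Suppose that the window is regular and no stage fails. If stage $p$ lasted for time $C_2p\Lambda$, some heavy block would receive time at least $(C_2p\Lambda-1)/N_0$. By (5.3), its weight would exceed $e^{(p+1)\Lambda}\mu$ while the walk is in it. Hence $\sigma_{p+1}\le\sigma_p+C_2p\Lambda$. By induction the stages continue until $T_4$, and $w_{B'}(T_4)\le e^{\bar a}\mu$. This contradicts (R1).

So eventually there is no such $\sigma$. Now let $t\in[T_1,T_3]$, let $B$ be the heaviest block at time $t$, and let $s\le t$ be the time of the last jump to a site of $B$. By (2.2), $w_B(t)\le4w_B(s)$, and then (R1) gives $s\ge T+2$. Hence, eventually,
$$w_{B'}(t)\ge c\,w_U(t)\quad\text{for every block }B'\text{ and all }t\in[T_1,T_3].\tag{5.4}$$
We add (5.4) to the definition of regularity.

**Step 2: the blocks are well connected.** We claim that for a small constant $\kappa_0>0$, eventually
$$w_U(t)\,R_t(i,j)<e^{-\kappa_0T}\qquad(i,j\in U,\ t\in[T_1,T_2]).\tag{5.5}$$
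Suppose that this first fails at time $\sigma$, for sites $i,j$. They lie in different blocks $B,B'$. Count time and local times from $\sigma$, and put
$$\bar w=w_U(0),\qquad R_t=R_t(i,j),\qquad\varepsilon=\bar wR_0\ge e^{-\kappa_0T},\qquad\Phi_k(t)=\int_0^t\frac{dL_k}{w_k}.$$

We first show that regularity makes $\Phi_i$ and $\Phi_j$ predictable from the state at time $\sigma$. Let $\hat w$ solve $(\log\hat w_k)'=(A\hat w)_k/\hat w_B$ on $B$, starting from $w(0)1_B$. Put
$$D_B=\int_0^\infty\frac{du}{\hat w_B(u)},$$
which is $\mathcal F_\sigma$-measurable. In a regular window the following hold for $t\le\eta T$.

- The vector $\hat w/\hat w_B$ follows the flow of $F$, along which $H$ is nondecreasing. Hence $c\le(\log\hat w_B)'\le\bar a$, and $D_B\asymp1/\bar w$ by (5.4).
- By (5.2) and Gronwall's lemma, $|\log w_k(t)-\log\hat w_k(L_B(t))|\le Ce^{-cT+Ct}$ for $k\in B$.
- By (R3) and (5.1), $\Phi_i(t)=\int_0^tdL_B/w_B+O(e^{-cT}/\bar w)$.
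- Some block has received time at least $(t-1)/N_0$. So $L_B(t)\ge ct-C$, by (5.3) and (5.4).

The same holds for $B'$. Consequently there are $c_2,c_3>0$ such that, in a regular window,
$$|\Phi_i(t)-D_B|+|\Phi_j(t)-D_{B'}|\le Ce^{-c_3t}/\bar w\qquad(0\le t\le c_2T).\tag{5.6}$$
Choose $C_3$ so that regularity implies $\Phi_i,\Phi_j<C_3/\bar w$ on this interval. We now show that irregularity has conditional probability at least $c$. Let $\varepsilon_0$ be a small constant.

*Case $\varepsilon\le\varepsilon_0$.* Let $t_*=c_3^{-1}\log(1/\varepsilon)$, which is at most $c_2T$ if $\kappa_0$ is small. Let $\tau$ be the minimum of $t_*$ and the time at which $\Phi_i$ reaches $C_3/\bar w$. For $|\lambda|R_0\le1/2$, put $g=1+\lambda G_{\{j\}}(\cdot,i)$. Then
$$\mathcal M^\lambda_t=\frac{g_t(X_t)}{g_0(X_0)}\exp\Big(-\int_0^t\frac{\mathcal Lg+\dot g}{g}(X_s)\,ds\Big)$$
is a martingale of mean one. By (2.4),
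$$\log\mathcal M^\lambda_t=\lambda(\Phi_i-\Phi_j)(t)-\lambda^2\int_0^t\frac{R_s\,d\Phi_i}{1+\lambda R_s}+O\big(|\lambda|R_0(1+t)\big).$$
Take $|\lambda|=\bar w/\sqrt\varepsilon$, so that $|\lambda|R_0=\sqrt\varepsilon$. Choose its sign so that $\lambda(D_B-D_{B'})\le0$.

In a regular window, the first term at time $\tau=t_*$ is at most $C\sqrt\varepsilon$, by (5.6). The second is at most $-c$, because $\Phi_i$ reaches $c/\bar w$ within a bounded time, during which $R_s\ge cR_0$. So for small $\varepsilon_0$ we have $\mathcal M_\tau^\lambda\le e^{-c}$ in a regular window. On every path, $(\mathcal M^\lambda_\tau)^2\le C\mathcal M^{2\lambda}_\tau$. By Cauchy–Schwarz,
$$1\le e^{-c}+C\,\mathbb P(\text{irregular}\mid\mathcal F_\sigma)^{1/2}.$$

*Case $\varepsilon>\varepsilon_0$.* By (5.6), there is a constant $t_*$ such that, in a regular window, the walk visits both $i$ and $j$ before time $t_*$. Let $f=G_{\{j\}}(\cdot,i)/R$. After exchanging $i$ and $j$ if necessary, $f(X_0)\ge1/2$.

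Off $j$ we have $\mathcal Lf=-1_i/(w_iR)$ and $\dot f\ge-Cf$. Hence
$$f_t(X_t)\exp\Big(Ct+\int_0^t\frac{d\Phi_i}{R_s}\Big)$$
is a submartingale until the walk hits $j$. Let $\tau$ be the minimum of $t_*$, the hitting time of $j$, and the time at which $\Phi_i$ reaches $C_3/\bar w$. Up to $\tau$ the exponent is bounded by a constant, since $R_s\ge c\varepsilon_0/\bar w$. Therefore $\mathbb P(X_\tau\ne j\mid\mathcal F_\sigma)\ge c$. In a regular window $X_\tau=j$.

This proves (5.5).

**Conclusion.** Lemma 2 for the set $U$, together with (5.5) and Borel–Cantelli, shows that $e^U$ eventually oscillates by at most $e^{-cT}$ on $[T_1,T_2]$. Also $\|x-x^U\|_1\le e^{-cT}$ there. Use (R2) and sum over the windows. ∎

## 6. Convergence and localization

In this section constants may be random. We have $n(t)=e^{ht+o(t)}$ and
$$dx=\big(\mathrm{diag}(x)-xx^{\mathsf T}\big)A\,dL+O(e^{-ct})\,dt.$$
In particular $x$ is eventually Lipschitz in $\|\cdot\|_1$. Put $J(x)=2\sum_ix_i((Ax)_i-H(x))^2$. By Proposition 6 and integration by parts, the increments over $[s,t]$ of
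$$x,\quad\ell,\quad\log n,\quad H(x)\qquad\text{equal}\qquad\int_s^tF(x),\quad\int_s^tAx,\quad\int_s^tH(x),\quad\int_s^tJ(x),\tag{6.1}$$
respectively, up to errors $O(e^{-cs})$. Therefore $\int^\infty J(x)<\infty$ and $J(x(t))\to0$. Moreover $H(x(t))$ converges, necessarily to $h$, and $H(x(t))\le h+O(e^{-ct})$.

**Convergence.** Up to $o(1)$, the vector $x(t)$ is carried by a set of at most $N_0$ sites. Choose times $t_k\to\infty$, and enumerations of these sets, such that the restriction of $A$ is always the same matrix and the restricted vectors converge. We obtain equilibria $q^k$, all copies of one vector, with $H(q^k)=h$ and $\|x(t_k)-q^k\|_1\to0$. The numbers $(Aq^k)_j$ range over a finite set. So those different from $h$ differ from it by at least some $\delta>0$.

There is $\delta'>0$, independent of $k$, such that $\|x-q^k\|_1\le\delta'$ implies
$$h-q^k\cdot Ax\le\bar a\sum_{j:(Aq^k)_j\ne h}x_j\le CJ(x).$$
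Consider the relative entropy $\mathcal V_k=\sum_iq^k_i\log(q^k_i/x_i)$, which is at least $\frac12\|x-q^k\|_1^2$. As long as $x$ stays within $\delta'$ of $q^k$, (6.1) gives
$$\mathcal V_k(t)-\mathcal V_k(t_k)=\int_{t_k}^t\big(H(x)-q^k\cdot Ax\big)+O(e^{-ct_k})\le C\int_{t_k}^\infty J(x)+O(e^{-ct_k}).$$
Both the right side and $\mathcal V_k(t_k)$ tend to $0$. Hence $\sup_{t\ge t_k}\|x(t)-q^k\|_1\to0$. So $x(t)$ converges to a finitely supported equilibrium $q$ with $H(q)=h$.

It follows that $\ell_j(t)/t\to(Aq)_j$ uniformly in $j$. Thus $(Aq)_j\le h$ for all $j$. Put $K=\{j:(Aq)_j=h\}$, so that $S\subseteq K\subseteq S\cup\partial S$. Lemma 4 gives
$$L_{G\setminus K}(\infty)<\infty.\tag{6.2}$$

**Localization on $\mathbb Z^d$.** If $L_i(\infty)=\infty$, all neighbours of $i$ are eventually visited. Since $K$ is finite, (6.2) shows that the walk spends a finite total time adjacent to unvisited sites. The number of visited sites thus has a finite compensator, and is finite.

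**The asymptotics in Theorem A.** The law of the iterated logarithm for Poisson processes gives $Z_j=w_j+O(1+w_j^{2/3})$. This transfers the convergence of $x$ and of $\ell_j/t$ to the discrete walk. Also, $j\in\mathcal R$ if and only if $j$ has a neighbour $i$ with $L_i(\infty)=\infty$. The set of such $i$ lies between $S$ and $K$. This proves the statements about $\mathcal R$.

Suppose that $K=S$. Then $x-x^S$ decays exponentially. Put $y=x^S-q$, and let $\pi$ be the orthogonal projection onto $T_S$. Since $\pi A\pi$ is symmetric,
$$|h-H(x^S)|=|y\cdot Ay|\le C|\pi Ay|^2\le CJ(x^S).$$
By (6.1), $\int_t^\infty J(x)\le CJ(x(t))+Ce^{-ct}$, so this integral decays exponentially. Since $\|F\|_1\le\sqrt J$, so does $x(t)-q$. Hence $L(t)-tq$ converges. This gives the polynomial rate and the limits of $Z_n(j)/n^{(Aq)_j/h}$.

**Generic weights.** By [BT, Remark 2], almost surely the support $S$ of every stable equilibrium is a clique containing an edge or a loop. The restriction of $A$ to such a clique is almost surely invertible, and then it determines $q$. For $j\in\partial S$, the equation $(Aq)_j=h$ is a nontrivial affine condition on the remaining weights, so it has probability zero.

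It remains to prove that $q$ is stable, and to prove Theorem B.

## 7. Stability

Here $G=V$ is finite. We now write $n=w_V$ and $x=w/n$, which changes $x$ by an exponentially small amount. Put $e=L-\int x$, and let $|\cdot|$ denote $\|\cdot\|_1$.

### 7.1. Two copies of the walk

Fix $W$ and sets $S\subseteq K$ with $|S|\ge2$. Suppose that with positive probability the limit $q$ has these sets $S$ and $K$. Among such equilibria, choose a point $q^*$ in the support of the law of $q$ on this event. For small $\delta>0$, the event $E$ that in addition $|q-q^*|<\delta/2$ has positive probability. Constants below may depend on $q^*$, **but not on $\delta$**. Put $U=S\cup\partial S$.

Let $\chi(t)$ be the largest number such that the edges of conductance at least $\chi(t)$ connect all sites of $S$. Then $1/\chi\asymp\max_{i,j\in S}R(i,j)$. Put $\varepsilon=n/\chi$, so that $\varepsilon\ge c/n$. When $|x-q^*|\le\delta$, we have $R(j,S)\le C/(w_jn)$ for $j\in\partial S$. So Lemma 2 applies to $U$ with parameter $C\varepsilon$.

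On $E$, $\varepsilon$ decays exponentially, by (5.5). By (6.1), each ratio $c_{ij}/n$ has an asymptotic exponential growth rate, which is attained uniformly over late time intervals. At late times, every edge with $c_{ij}\ge\chi$ has a positive rate. Thus $\varepsilon(t')\le2\varepsilon(t)$ for all large $t$ and all $t'\ge t$.

On $E$ we also have $w_{V\setminus U}=n^{o(1)}$. Apply Lemma 1 on the intervals $[k,k+2]$, starting at the first visit to $U$, with $O=S$, $\beta=C/n$ and $\rho=n^{-2/3}$. By Borel–Cantelli, on $E$ and for large $t$,
$$L_{V\setminus U}(\infty)-L_{V\setminus U}(t)+\int_t^\infty x_{V\setminus U}\le n(t)^{-3/5}.\tag{7.1}$$

Restart time, and $e$, at a late time $t$. From now on, $n$ and $\varepsilon$ without an argument in a bound denote their values at the restart. Let $\zeta$ be the first time $s$ at which one of the following fails:
$$|x(s)-q^*|<\delta,\qquad\varepsilon(s)<3\varepsilon,\qquad\max_j|\ell_j(s)-\ell_j(0)-(Aq^*)_js|<1+\bar a\delta s.\tag{7.2}$$
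Let $\mathcal G$ be the event that $E$ holds, $\zeta=\infty$, and (7.1) holds at the restart.

Almost surely on $E$, the event $\mathcal G$ holds for all late restart times. By Lévy's zero–one law, its conditional probability tends to $1$ on $E$ along any sequence of stopping times tending to infinity. We may therefore fix an arbitrarily late state from which $\mathbb P(\mathcal G)\ge1-\delta$. Run two independent copies from this state, and mark the second with tildes.

Put $\mathbf B=(\mathrm{diag}(q^*)-q^*q^{*\mathsf T})A$. This matrix maps into $T_S$. On $T_S$ it is self-adjoint for the product $\sum u_iv_i/q^*_i$, with quadratic form $v\cdot Av$. Fix a small $\mu>0$, below all positive eigenvalues of $\mathbf B$, and put $\|y\|=\sup_se^{-\mu s}|y(s)|$.

Let $M$ be the martingale of Lemma 2 for $U$, stopped at $\zeta$ and extended by zero off $U$. Summing over unit intervals gives $\mathbb E\|M\|^4\le C\varepsilon^2$. On $\mathcal G$, the total variation of $e-e^U$ is $O(n^{-3/5})$. For a late enough restart we thus have, on $\mathcal G$,
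$$\|e-M\|\le C(\varepsilon+n^{-3/5})\le\delta\sqrt\varepsilon.$$
Put $Y=\|M\|+\|\tilde M\|+\sqrt\varepsilon$, so that $\mathbb EY^2\le C\varepsilon$.

Let $y=L-\tilde L$ and $y^0=y-(e-\tilde e)$. The derivative of $x$ as a function of $L$ is $(\mathrm{diag}(x)-xx^{\mathsf T})A$. On $\mathcal G\cap\tilde{\mathcal G}$ it equals $\mathbf B+O(\delta)$ along the segment from $\tilde L$ to $L$. Hence
$$(y^0)'=x-\tilde x=\mathbf By^0+g,\qquad g=\mathbf B(e-\tilde e)+O(\delta|y|),\qquad y^0(0)=0.$$
The function $y^0$ grows at most linearly. Use variation of constants, forwards from $0$ for the nonpositive eigenvalues and backwards from $\infty$ for the positive ones. This gives $\|y^0\|\le C\|g\|$. It also gives $\int_0^\infty e^{-\lambda s}\psi\cdot g\,ds=0$ for each left eigenvector $\psi$ with eigenvalue $\lambda>0$. For small $\delta$ we conclude that, on $\mathcal G\cap\tilde{\mathcal G}$,
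$$\|y\|\le CY,\qquad\Big|\int_0^\infty e^{-\lambda s}\psi\cdot d(M-\tilde M)\Big|\le C\delta Y.\tag{7.3}$$

In each of the next two subsections, we find a centred random variable $I$ and a number $\alpha>0$ with
$$\mathbb EI^2\ge c\alpha,\qquad\mathbb EI^4\le C\alpha^2,\qquad\mathbb E\big[(I-\tilde I)^2;\ \mathcal G\cap\tilde{\mathcal G}\big]\le C\delta\alpha.\tag{7.4}$$
This is impossible for small $\delta$, because independence and Cauchy–Schwarz would give $2c\alpha\le\mathbb E(I-\tilde I)^2\le C\sqrt\delta\,\alpha$.

### 7.2. End of the proof of Theorem A

We already know that $(Aq)_j\le h$ for all $j$. Suppose that $q$ is unstable with positive probability. Then we can choose $S$ above so that $v\cdot Av>0$ for some $v\in T_S$. In particular $\mathbf B$ has a positive eigenvalue.

We choose an eigenvector $v\in T_S$ with eigenvalue $\lambda>0$, and a set $P$, such that $|v_P|\ge c$ and $\mathcal E(1_P)\le C\chi$ at the restart.

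- If $S$ is connected, then $\chi\asymp n^2$. Take any such eigenvector, and $P=\{i\}$ with $v_i\ne0$.
- If $S$ is disconnected, then $\chi\le C\delta n^2$, while edges inside $S$ have conductance at least $cn^2$. Let $P$ be the cluster of a site of $S$ formed by the edges of conductance greater than $\chi$. Then $P\cap S$ is a nonempty proper union of components of $S$. The vector $v=q^*(1_P-q^*_P)$ satisfies $\mathbf Bv=H(q^*)v$ and $v_P=q^*_P(1-q^*_P)>0$.

The vector $\psi=Av$ is a left eigenvector of $\mathbf B$, with $q_i^*\psi_i=\lambda v_i$ and $q^*\cdot\psi=0$. Put $I=\int_0^\infty e^{-\lambda s}\psi\cdot dM$.

On $[0,1\wedge\zeta]$, the vector $b$ that Lemma 2 associates with $\psi$ satisfies $b\cdot1_P=n(s)(\lambda v_P+O(\delta))$. Hence
$$\frac{\mathcal E^*(b)}{w_U}\ge\frac{(b\cdot1_P)^2}{w_U\,\mathcal E(1_P)}\ge c\varepsilon.$$
By (2.5) and the orthogonality of martingale increments, $\mathbb EI^2\ge c\varepsilon$. Since $|I|\le C\|M\|$, we have $\mathbb EI^4\le C\varepsilon^2$. With (7.3), this gives (7.4) for $\alpha=\varepsilon$, a contradiction. ∎

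### 7.3. Proof of Theorem B

Let $V_0,V_1$ be the two sides of $G$, and write $S_r=S\cap V_r$ and $K_r=K\cap V_r$. By [BT, Theorem 2], the support of the stable equilibrium $q$ is complete bipartite, with $q_{S_0}=q_{S_1}=h=1/2$. So $K_r$ is the set of sites adjacent to all of $S_{1-r}$.

Suppose that $K\ne S$ with positive probability, and use the setting of Section 7.1. Since $S$ is connected, $\varepsilon(s)\asymp1/n(s)$ before $\zeta$.

Some $i\in K_0$ and $j\in K_1$ are not adjacent. Otherwise, by (6.2), the levels within each $K_r$ would have bounded differences, which forces $K=S$.

For $k\in K_r$, let $\nu_k$ be the fraction of $w_{K_{1-r}}$ carried by sites not adjacent to $k$. It vanishes for $k\in S$. Put
$$\upsilon=\sum_{k\in K}x_k\nu_k^2,\qquad\Xi=\log\frac{x_{S_0}}{x_{K_0}}-\log\frac{x_{S_1}}{x_{K_1}}.$$
On $E$ we have $\Xi\to0$. The nonadjacent pair shows that $\upsilon=n^{-o(1)}$ at late restart times. By (7.2), before $\zeta$,
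$$n(s)\asymp n\,e^{s/2+O(\delta s)},\qquad\upsilon(s)\asymp\upsilon\,e^{O(\delta s)},\qquad x_{V\setminus K}(s)\le Cn^{-c_4}e^{-c_4s}.\tag{7.5}$$
Here $\upsilon=\upsilon(0)$, and $c_4>0$ depends only on $q^*$. We take $\mu<c_4$ and $\alpha=\upsilon/n$.

Let $\psi$ be the gradient of $\Xi$ as a function of $L$. It is a smooth function of $x$ near $q^*$, with $\psi_k=-\nu_k$ on $K_0$ and $\psi_k=\nu_k$ on $K_1$. Put $I=\int_0^\zeta\psi\cdot dM$. Integration by parts on unit intervals gives, on $\mathcal G$,
$$0=\Xi(0)+\int_0^\infty\psi\cdot x\,ds+I+O(n^{-3/5}).\tag{7.6}$$

*The martingale term.* The set $S$ is connected, and every site of $U$ is adjacent to it. Hence $\mathcal E(g)\ge c\,n(s)^2\,\mathrm{Var}_{x^U}(g)$ before $\zeta$. Also $\mathcal E(1_k)\le w_kn(s)$. These two bounds give $\mathcal E^*(b)\asymp\mathrm{Var}_{x^U}(\psi)$. Since $\psi$ vanishes on $S$, which carries most of the mass,
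$$c\,\upsilon(s)\le\mathcal E^*(b)\le C\big(\upsilon(s)+x_{V\setminus K}(s)\big).$$
By (2.5), $\mathbb EI^2\ge c\alpha$. By (2.5), (7.5) and the John–Nirenberg inequality, the contribution of $[k,k+1]$ to $I$ has fourth moment at most $C\alpha^2e^{-k/2}$. Hence $\mathbb EI^4\le C\alpha^2$.

*The drift term.* We have
$$\sum_{k\in K}x_k\psi_k=\frac{x_{K_1}-x_{K_0}}{x_{K_0}x_{K_1}}\sum_{i\in K_0,\ j\in K_1,\ i\not\sim j}x_ix_j.$$
The last sum is at most $\sum_{k\in K\setminus S}x_k\nu_k\le\sqrt{\delta\upsilon(s)}$. Put $\Theta=w_{V_1}-w_{V_0}$. Then $\psi\cdot x=g_1+g_2$, where
$$|g_1|\le C\sqrt{\delta\upsilon(s)}\,\frac{|\Theta(s)|}{n(s)},\qquad g_2=\sum_{k\notin K}x_k\varphi_k(x),$$
and the functions $\varphi_k$ are smooth near $q^*$.

The walk alternates between the two sides, so $Z_{V_1}-Z_{V_0}$ is bounded. Therefore $\Theta$ stays within a bounded distance of a martingale with unit jumps and bracket $n(s)-n(0)$. A martingale with bounded jumps either converges or oscillates, so we may choose the restart at a time when $|\Theta|\le\sqrt n$. Then $\mathbb E\,\Theta(s\wedge\zeta)^2\le Cne^{s/2+C\delta s}$. By (7.5) and Minkowski's inequality,
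$$\mathbb E\Big(\int_0^\zeta|g_1|\,ds\Big)^2\le C\delta\alpha.$$

On $\mathcal G\cap\tilde{\mathcal G}$ we have $|g_2-\tilde g_2|\le C(x_{V\setminus K}+\tilde x_{V\setminus K})|y|$. By (7.3) and (7.5),
$$\int_0^\infty|g_2-\tilde g_2|\,ds\le Cn^{-c_4}Y.$$
The right side has second moment $O(n^{-1-2c_4})=o(\alpha)$.

Subtracting the two copies of (7.6) now gives the last bound in (7.4), a contradiction. So $K=S$ almost surely, which is strict stability. ∎

### 7.4. Proof of Theorem C

Localization was proved in Section 6. By Theorems A and B, the limit is strictly stable and $\mathcal R=S\cup\partial S$. The support $S$ is complete bipartite, and it contains every site adjacent to the whole of one of its sides.

If one side is a single site, the other therefore consists of all its $2d$ neighbours. Otherwise both sides have exactly two sites, because two distinct sites of $\mathbb Z^d$ have at most two common neighbours. Then $S$ is a unit square.

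In the first case $S\cup\partial S$ is a ball of radius $2$ in the graph distance, with $2d^2+2d+1$ sites. In the second it has $4+4(2d-2)=8d-4$ sites. ∎
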